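\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\1{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Permutations of unitary vertex operator algebras:\\ The Cardy bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The character of an arbitrary simple unitary vertex operator algebra $V$ of central charge $c$ is shown to satisfy $\tr_Ve^{-\beta L(0)}\le e^{\pi^2c/6\beta}$ for all $\beta>0$. In particular $\dim V_n\le e^{2\pi\sqrt{cn/6}}$, and every conformal net satisfies the trace class condition. The proof uses cyclic permutations of tensor powers and the energy inequality for the Virasoro algebra.
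\end{abstract}

\section{Introduction}

This paper takes as its starting point the work of Dong, Xu and Yu \cite{DXY} on 2-permutation orbifolds of lattice vertex operator algebras. Their determination of the fusion rules rests on quantum dimensions \cite{DJX}, that is, on the behavior of characters as $q\to1$. We study this behavior for an arbitrary simple unitary vertex operator algebra $V$ of central charge $c$, and prove that
\begin{equation}\label{main}
\tr_Ve^{-\beta L(0)}\le e^{\pi^2c/6\beta}\quad(\beta>0),\qquad
\sum_{m\le n}\dim V_m\le e^{2\pi\sqrt{cn/6}}\quad(n\ge0).
\end{equation}
We also prove that $\log\dim V_n\sim2\pi\sqrt{gn/6}$ for some $0<g\le c$, unless $V=\C\1$. Neither rationality nor $C_2$-cofiniteness nor finite generation is assumed.

For rational $C_2$-cofinite vertex operator algebras the growth of $\dim V_n$ is given by Cardy's formula \cite{Ca}, which follows from modular invariance \cite{Z,DM2}. This theory now covers all finite orbifolds of strongly rational vertex operator algebras \cite{CM,Mc,R}. Much less is known without modular invariance. A finite set of strong generators bounds the growth, but in terms of the number of generators. For a general unitary vertex operator algebra it was, to our knowledge, not known that the character converges at any point. The same is true for conformal nets, where the trace class condition $\tr e^{-\beta L(0)}<\infty$ and the growth of this trace have been taken as hypotheses \cite{BDL,KL}. What has been derived from conformal covariance is the weaker split property \cite{MTW}.

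The uniformity of (\ref{main}) is of interest even in the rational case, since an asymptotic formula says nothing about a fixed weight space. Dong and Mason \cite{DM2} bounded the rank of $V_1$ by the effective central charge. A bound on every $\dim V_n$ in terms of $c$ alone is the chiral form of the bound on the spectrum predicted by the precompactness conjecture of Kontsevich and Soibelman \cite{KS}. Bounds of this kind were obtained in \cite{HS} for modular invariant theories of small central charge without relevant operators. Our results concern the spectrum of the vacuum module. We do not prove a uniform bound on structure constants, which full precompactness would require.

The proof has two parts. In the first we place $k$ vectors at the $k$-th roots of unity, as in the twisted module of $V^{\otimes k}$ for a $k$-cycle \cite{BDM}. Counting zeros and poles shows that the weights up to $k^2n$ contain at least half of the $k$-th tensor power of the quasi-primary space of weight $n$. This turns any asymptotic bound into an exact one, and it does not need unitarity. In the second part we obtain the asymptotic bound. The orthonormal primary vectors $\phi_1,\dots,\phi_N$ of weight $n$ define a function $R$ on $[0,1]$, the two point function of the 2-permutation twist field, with $R(0)=N^2$ and $R(1)=N$. The energy inequality limits the rate at which $R$ can decrease, and so it limits $N$. Cardy's constant comes from $\int_0^1dx/\sqrt{x(1-x)}=\pi$.

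Several ideas are borrowed. The energy inequality is due to Fewster and Hollands \cite{FH}. The function $R$ computes the second R\'enyi entropy of an excited state in \cite{ABS}. Positivity of four point functions in a well chosen conformal frame is exploited in \cite{MSZ}, and the appearance of Cardy's density in the crossing kernel of the Virasoro vacuum block is known in physics \cite{CMMT}. Proposition \ref{cyclic} is a quantitative relative of the linear independence lemma in \cite{DM1}. Estimates of modes by zero modes of products, as in Lemma \ref{zero}, are familiar from work on energy bounds \cite{CTW,CT}.

In \S2 and \S3 we collect what is needed about unitary vertex operator algebras and the Virasoro algebra. Cyclic permutations and the growth are treated in \S4. In \S5 we study $R$ and count primary vectors. The main theorem and its consequences are in \S6.

\section{Preliminaries}

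Let $(V,Y,\1,\omega)$ be a vertex operator algebra of central charge $c$, with $Y(a,z)=\sum a_nz^{-n-1}$ and $Y(\omega,z)=\sum L(n)z^{-n-2}$. As usual the weight spaces $V_n$ are finite dimensional. For homogeneous $a$ we write $a(m)=a_{m+\wt a-1}$, which lowers weights by $m$. We set $o(a)=a(0)$ and extend $o$ linearly. Let $\pi_m$ be the projection onto $V_m$, and put
\[
d_V(n)=\sum_{m\le n}\dim V_m,\qquad Z_V(\beta)=\tr_Ve^{-\beta L(0)}\in(0,\infty].
\]
We denote by $Q_n$ the space of quasi-primary vectors of weight $n$, those killed by $L(1)$. The subspace of primary vectors, those killed by all $L(k)$ with $k>0$, is denoted by $P_n$.

\begin{definition}
$V$ is of \emph{CFT type} if $V_n=0$ for $n<0$ and $V_0=\C\1$. It is \emph{self dual} if it has a nondegenerate invariant bilinear form.
\end{definition}

Assume from now on that $V$ is self dual and of CFT type. Then $L(1)V_1=0$, and
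\begin{equation}\label{sl2}
V=\C\1\oplus\bigoplus_{l\ge1}\bigoplus_{j\ge0}L(-1)^jQ_l
\end{equation}
is an orthogonal decomposition \cite{FHL,Li,DLM}. The bilinear form $B$ on $Q_n$ given by $b(n)a=B(b,a)\1$ is a nonzero multiple of the invariant form, so it is nondegenerate.

We recall the properties of products of vertex operators \cite{FHL}. Let $a^1,\dots,a^k$ have weights $n_1,\dots,n_k$ and let $v\in V$. Every component $\pi_mY(a^1,z_1)\cdots Y(a^k,z_k)v$ is the expansion of a rational function, and we use the same notation for that function. It is unchanged when the pairs $(a^i,z_i)$ are permuted. Its poles lie on $z_i=0$ and $z_i=z_j$, and the latter have order at most $n_i+n_j$. For $v=\1$ it has no pole on $z_i=0$ and is homogeneous of degree $m-\sum n_i$. The correlation functions are defined by
\[
\langle a^1,\dots,a^k\rangle(z_1,\dots,z_k)\1=\pi_0Y(a^1,z_1)\cdots Y(a^k,z_k)\1 .
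\]
They are M\"obius covariant when the $a^i$ are quasi-primary. For distinct points with $|w_j|>|z_i|$ for all $i,j$ we have
\begin{multline}\label{cluster}
\langle b^1,\dots,b^l,a^1,\dots,a^k\rangle(w_1,\dots,w_l,z_1,\dots,z_k)\1\\
=\sum_{m\ge0}\pi_0Y(b^1,w_1)\cdots Y(b^l,w_l)\,\pi_mY(a^1,z_1)\cdots Y(a^k,z_k)\1 .
\end{multline}
Indeed, after $z_i$ is replaced by $tz_i$, the right side is the Laurent expansion of the left side at $t=0$, and there is no pole in $0<|t|\le1$.

\begin{definition}[\cite{DL,CKLW}]
A vertex operator algebra is \emph{unitary} if it has an antilinear involutive automorphism $\theta$ and a positive definite Hermitian form with $(\1,\1)=1$ such that
\[
(Y(e^{zL(1)}(-z^{-2})^{L(0)}a,z^{-1})u,v)=(u,Y(\theta a,z)v)\qquad(a,u,v\in V).
\]
A quasi-primary vector $a$ is \emph{Hermitian} if $a(m)^*=a(-m)$ for all $m$.
\end{definition}

\begin{remark}
The following facts can be found in \cite{DL,CKLW}. A simple unitary vertex operator algebra is self dual and of CFT type, and its tensor powers are simple and unitary. One has $L(k)^*=L(-k)$, so $V$ is spanned by the Virasoro descendants of primary vectors and (\ref{sl2}) is orthogonal for the Hermitian form. Also $c>0$ unless $V=\C\1$. The map $(-1)^n\theta$ is an antiunitary involution of $Q_n$ which preserves $P_n$, and its fixed points are Hermitian. Hence $Q_n$ and $P_n$ have orthonormal bases of Hermitian vectors. Our Hermitian forms are linear in the second argument.
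\end{remark}

For $u\in V_l$ consider Zhu's product $u*u=\sum_{j=0}^l\binom lju_{j-1}u$, which lies in $\bigoplus_{m\le2l}V_m$. The Jacobi identity gives
\[
o(u*u)=\sum_{m\ge0}u(-m)u(m)+\sum_{m>0}u(-m)u(m).
\]
So if $V$ is unitary and $u$ is Hermitian, then
\begin{equation}\label{zhu}
\|o(u)v\|^2\le(v,o(u*u)v)\qquad(v\in V).
\end{equation}

\section{The energy inequality}

Let $V$ be simple and unitary, with Hilbert space completion $\mathcal H$. A vector of $\mathcal H$ is \emph{smooth} if it lies in the domain of every power of $L(0)$. For a smooth real function $f(t)=\sum f_ke^{ikt}$ on the circle put $T(f)=\sum f_kL(k)$. The series converges on smooth vectors.

By \cite{GW}, the action of the Virasoro algebra integrates to a projective unitary representation $U$ of the group of orientation preserving diffeomorphisms of the circle, which preserves smooth vectors. The operators $\Theta(f)=T(f)-\frac c{24}f_0$ obey the usual transformation law (see \cite{FH}). In the angular variable it reads
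\begin{equation}\label{law}
U(\gamma)\Theta(f)U(\gamma)^*=\Theta\big((\gamma'f)\circ\gamma^{-1}\big)-\frac c{24\pi}\int_0^{2\pi}f\cdot\Big(\frac{\gamma'''}{\gamma'}-\frac32\frac{\gamma''^2}{\gamma'^2}\Big)dt .
\end{equation}
We need the inequality of \cite{FH} in the following form.

\begin{proposition}\label{qei}
If $\psi$ is a smooth positive function on the circle and $s\in\mathcal H$ is smooth, then
\[
(s,T(\psi^2)s)\ge-\frac c{12\pi}\,\|s\|^2\int_0^{2\pi}\psi'(t)^2dt .
\]
\end{proposition}

\begin{proof}
Let $f=\psi^2$ and let $\kappa$ be the harmonic mean of $f$, so that $\kappa\le f_0$. There is a diffeomorphism $\gamma$ with $\gamma'=\kappa/f$. Its Schwarzian derivative is $-2\psi''/\psi$. After an integration by parts, (\ref{law}) becomes
\[
U(\gamma)T(f)U(\gamma)^*=\kappa L(0)+\frac c{24}(f_0-\kappa)-\frac c{12\pi}\int_0^{2\pi}\psi'^2dt .
\]
The first two terms on the right are nonnegative.
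\end{proof}

\section{Cyclic permutations and the growth}

In this section $V$ is self dual and of CFT type. It need not be unitary.

\begin{proposition}\label{cyclic}
For all $n,k\ge1$ we have $(\dim Q_n)^k\le2\,d_V(k^2n)$.
\end{proposition}

\begin{proof}
Let $\zeta=e^{2\pi i/k}$. Define linear maps $\Phi_m:Q_n^{\otimes k}\to V_m$ by
\[
\Phi_m(a^1\otimes\cdots\otimes a^k)=\pi_mY(a^1,\zeta)Y(a^2,\zeta^2)\cdots Y(a^k,\zeta^k)\1 .
\]
Let $K$ be the common kernel of the $\Phi_m$ with $m\le k^2n$. Its codimension is at most $d_V(k^2n)$. It suffices to show that $K$ is totally isotropic for the nondegenerate form $B^{\otimes k}$, since then its codimension is at least $\frac12(\dim Q_n)^k$.

For $\xi=a^1\otimes\cdots\otimes a^k$ and $\eta=b^1\otimes\cdots\otimes b^k$ put
\[
f_{\xi,\eta}(z)=z^{kn}\langle b^1,\dots,b^k,a^1,\dots,a^k\rangle(\zeta,\dots,\zeta^k,\zeta z,\dots,\zeta^kz),
\]
and extend this bilinearly. It is a rational function of $z$. In $\C^\times$ it can have poles only at the $k$-th roots of unity. At each of them $k$ pairs of points collide, so the order is at most $2kn$. Thus there are at most $2k^2n$ poles in $\C^\times$, counted with multiplicity. At $z=1$ the vector $b^i$ meets $a^i$, and the most singular term of their operator product is $B(b^i,a^i)(\zeta^i-\zeta^iz)^{-2n}\1$. Hence
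\begin{equation}\label{lead}
\lim_{z\to1}(1-z)^{2kn}f_{\xi,\eta}(z)=B^{\otimes k}(\eta,\xi).
\end{equation}

By (\ref{cluster}) and homogeneity, $f_{\xi,\eta}(z)=\sum_{m\ge0}\lambda_\eta(\Phi_m\xi)z^m$ for $|z|<1$, where $\lambda_\eta$ is a linear functional on $V$. The correlation function is symmetric and homogeneous of degree $-2kn$, so $f_{\xi,\eta}(z)=f_{\eta,\xi}(1/z)$. If $\xi,\eta\in K$, then $f_{\xi,\eta}$ therefore vanishes to order at least $k^2n+1$ at both $0$ and $\infty$. It has more zeros than poles, so it is identically zero. By (\ref{lead}), $B^{\otimes k}(\eta,\xi)=0$.
\end{proof}

\begin{definition}
The \emph{growth} of $V$ is the number $g=g_V\in[0,\infty]$ defined by
\[
2\pi\sqrt{g/6}=\liminf_{n\to\infty}\frac{\log d_V(n)}{\sqrt n}.
\]
\end{definition}

\begin{proposition}\label{growth}
The lower limit in this definition is a limit. If $g<\infty$, then:

(i) $\beta\log Z_V(\beta)\to\pi^2g/6$ as $\beta\to0$;

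(ii) the growth of $V^{\otimes r}$ is $rg$;

(iii) $Z_V(\beta)\le e^{\pi^2g/6\beta}$ for all $\beta>0$, and $d_V(n)\le e^{2\pi\sqrt{gn/6}}$ for all $n\ge0$.
\end{proposition}

\begin{proof}
We may assume $g<\infty$. Fix $n\ge1$ with $Q_n\neq0$. For $m\ge n$, Proposition \ref{cyclic} gives
\[
\lfloor\sqrt{m/n}\rfloor\log\dim Q_n\le\log(2d_V(m)).
\]
Dividing by $\sqrt m$ and taking the lower limit, we get $\dim Q_n\le e^{2\pi\sqrt{gn/6}}$. By (\ref{sl2}),
\begin{equation}\label{poly}
d_V(n)\le(n+1)^2e^{2\pi\sqrt{gn/6}} .
\end{equation}
So the upper limit equals the lower limit.

Let $0<\delta<\beta$. Since $2\pi\sqrt{gn/6}\le(\beta-\delta)n+\frac{\pi^2g}{6(\beta-\delta)}$, we obtain from (\ref{poly})
\begin{equation}\label{delta}
Z_V(\beta)\le A_\delta\exp\frac{\pi^2g}{6(\beta-\delta)},\qquad A_\delta=\sum_{n\ge0}(n+1)^2e^{-\delta n}.
\end{equation}
We have $A_\delta=O(\delta^{-3})$ as $\delta\to0$. Taking $\delta=\epsilon\beta$ with $\epsilon$ arbitrarily small gives $\limsup\beta\log Z_V(\beta)\le\pi^2g/6$. The opposite inequality for the lower limit follows from $Z_V(\beta)\ge d_V(n)e^{-\beta n}$ with $n=\lfloor\pi^2g/6\beta^2\rfloor$. This proves (i).

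The algebra $V^{\otimes r}$ is self dual and of CFT type. Its growth is finite because $d_{V^{\otimes r}}(n)\le d_V(n)^r$. As $Z_{V^{\otimes r}}=Z_V^r$, (ii) follows from (i).

The constant $A_\delta$ does not depend on $V$. Apply (\ref{delta}) to $V^{\otimes r}$, take $r$-th roots, and let first $r\to\infty$ and then $\delta\to0$. This gives the first inequality in (iii). The second follows by taking the infimum over $\beta$ in $d_V(n)\le e^{\beta n}Z_V(\beta)$.
\end{proof}

\section{The 2-permutation and primary vectors}

In this section $V\ne\C\1$ is simple and unitary. Let $n\ge1$, and let $\phi_1,\dots,\phi_N$ be orthonormal Hermitian vectors in $P_n$, with $N\ge1$. We do not require them to span $P_n$. Define two series with nonnegative coefficients,
\[
G(x)=\sum_{m\ge0}\Big\|\sum_i\phi_i(n-m)\phi_i\Big\|^2x^m,\qquad
H(y)=\sum_{m\ge0}h_my^m,\quad h_m=\sum_{i,j}\|\phi_j(n-m)\phi_i\|^2 .
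\]
Since $\phi_j(n)\phi_i=\delta_{ij}\1$, we have $G(0)=N^2$ and $H(0)=N$. Throughout this section $y=1-x$.

\begin{lemma}\label{crossing}
(i) The series $G$ and $H$ converge in the unit disc, and $y^{2n}G(x)=x^{2n}H(y)$ for $0<x<1$.

(ii) Let $0<r<1$ and $x=4r^2/(1+r^2)^2$. Then
\[
s=\sum_{m\ge0}\sum_i\pi_mY(\phi_i,r)Y(\phi_i,-r)\1
\]
is a smooth vector of $\mathcal H$, and $\|s\|^2=(2r)^{-4n}G(x)$.

(iii) $L(k)s=r^k(L(0)+2nk)s$ for all even $k\ge0$.
\end{lemma}

\begin{proof}
Put $W=\sum_{i,j}\langle\phi_j,\phi_j,\phi_i,\phi_i\rangle$ and $z_{ab}=z_a-z_b$. By M\"obius covariance there is a rational function $F$ with
\[
W(z_1,z_2,z_3,z_4)=(z_{12}z_{34})^{-2n}F\Big(\frac{z_{12}z_{34}}{z_{13}z_{24}}\Big).
\]
Multiply by $z_1^{2n}$ and let $(z_1,z_2,z_3,z_4)\to(\infty,1,x,0)$. For $0<|x|<1$ we get
\[
x^{-2n}F(x)=\sum_{i,j}(\phi_j,Y(\phi_j,1)Y(\phi_i,x)\phi_i)=x^{-2n}G(x).
\]
Next multiply by $z_4^{2n}$ and let $(z_1,z_2,z_3,z_4)\to(1,y,0,\infty)$. For $0<|y|<1$ we get
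\[
(1-y)^{-2n}F(1-y)=\sum_{i,j}(\phi_i,Y(\phi_j,1)Y(\phi_j,y)\phi_i)=y^{-2n}H(y).
\]
This proves (i).

For real $z$ the adjoint of $Y(\phi_j,z)$ is $z^{-2n}Y(\phi_j,1/z)$. Hence (\ref{cluster}) gives
\[
\sum_m\|\pi_ms\|^2=r^{-4n}W(-1/r,1/r,r,-r).
\]
At these points $z_{12}z_{34}=-4$ and the cross ratio is $x$, which gives the norm. By homogeneity $\pi_ms$ is $r^{m-2n}$ times a vector independent of $r$. The sum converges for every $r<1$, so $\|\pi_ms\|$ decays exponentially and $s$ is smooth. This proves (ii).

For $k\ge0$ we have $L(k)\1=0$ and $[L(k),Y(\phi_i,z)]=z^k(z\partial_z+n+nk)Y(\phi_i,z)$. If $k$ is even, then $z^k=r^k$ at both points $z=\pm r$. Comparison with the case $k=0$ gives (iii).
\end{proof}

\begin{definition}
For $0\le x<1$ put $R(x)=y^{2n}G(x)$. Thus $R>0$, $R(0)=N^2$, and $R(x)=x^{2n}H(y)$ for $x>0$.
\end{definition}

\begin{remark}
In physical terms, $R/N^2$ is the normalized expectation of two twist fields for the transposition of $V\otimes V$, in two copies of the uniform mixture of the $\phi_i$. The twist fields sit at the ends of an arc of length $\ell$, where $x=\sin^2(\ell/4)$; see \cite{ABS}. This interpretation is not used in the proofs.
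\end{remark}

The next result is the main estimate.

\begin{proposition}\label{differential}
For $0<x<1$,
\[
-\frac{R'(x)}{R(x)}\le\frac{2\sqrt{cn/6}}{\sqrt{xy}}+\frac c{8y}.
\]
\end{proposition}

\begin{proof}
Take $r$ and $s$ as in Lemma \ref{crossing}. We have $\sqrt y=(1-r^2)/(1+r^2)$ and $r\partial_r=2x\sqrt y\,\partial_x$. Since $\|\pi_ms\|^2$ is proportional to $r^{2m-4n}$,
\[
E:=\frac{(s,L(0)s)}{\|s\|^2}=\frac r2\partial_r\log(r^{4n}\|s\|^2)=x\sqrt y\,\frac{G'(x)}{G(x)}.
\]
By Lemma \ref{crossing}(iii) and $L(k)^*=L(-k)$,
\[
(s,L(k)s)=r^{|k|}(E+2n|k|)\|s\|^2\qquad(k\in2\Z).
\]
Put $\Delta=1-x\cos^2t=\sin^2t+y\cos^2t$ and consider the Poisson kernel
\[
\Pi(t)=\sum_{k\in2\Z}r^{|k|}e^{ikt}=\frac{1-r^4}{1-2r^2\cos2t+r^4}=\frac{\sqrt y}{\Delta}.
\]
For a smooth real $f$ of period $\pi$ we get $(s,T(f)s)=\frac{\|s\|^2}{2\pi}\int_0^{2\pi}f\rho\,dt$, where
\[
\rho=E\,\Pi+2n\,r\partial_r\Pi
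=\frac{xy}\Delta\Big(\frac{G'}G-\frac{2n}y+\frac{4n\cos^2t}\Delta\Big)
=\frac{xy}\Delta\Big(\frac{R'}R+\frac{4n\cos^2t}\Delta\Big).
\]
Proposition \ref{qei} now says that
\begin{equation}\label{schrodinger}
\int_0^\pi\rho\,\psi^2dt+\frac c6\int_0^\pi\Big(\frac{d\psi}{dt}\Big)^2dt\ge0
\end{equation}
for every smooth positive $\psi$ of period $\pi$. By mollifying and adding a small constant, (\ref{schrodinger}) extends to nonnegative Lipschitz functions of period $\pi$.

Change the variable by $\tan u=\sqrt y\cot t$, with $-\pi/2<u<\pi/2$. Then
\[
\Big|\frac{du}{dt}\Big|=\frac{\sqrt y}\Delta,\qquad\sin^2u=\frac{y\cos^2t}\Delta,\qquad\frac y\Delta=y+x\sin^2u .
\]
After multiplication by $\sqrt y/x$, the inequality (\ref{schrodinger}) becomes
\begin{equation}\label{rayleigh}
-y\frac{R'}R\int\psi^2du\le4n\int\psi^2\sin^2u\,du+\frac c6\int\Big(\frac yx+\sin^2u\Big)\Big(\frac{d\psi}{du}\Big)^2du .
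\end{equation}
Put $\mu=\sqrt{24nx/(cy)}$, so that
\[
\frac{2n}\mu=\frac{cy\mu}{12x}=\sqrt{\frac{cny}{6x}} .
\]
We have to show that $-yR'/R\le4n/\mu+c/8$.

If $\mu<2$, take $\psi=1$. Then (\ref{rayleigh}) gives $-yR'/R\le2n\le4n/\mu$.

If $\mu\ge2$, take $\psi=\cos^\lambda u=(|\sin t|/\sqrt\Delta)^\lambda$ with $\lambda=\mu-1\ge1$. Then $(d\psi/du)^2=\lambda^2\psi^2\tan^2u$. The averages of $\sin^2u$, $\tan^2u$ and $\sin^2u\tan^2u=\tan^2u-\sin^2u$ with respect to $\cos^{2\lambda}u\,du$ are
\[
\frac1{2\lambda+2},\qquad\frac1{2\lambda-1},\qquad\frac3{(2\lambda-1)(2\lambda+2)} .
\]
For $\lambda\ge1$ we have $\lambda^2/(2\lambda-1)\le(\lambda+1)/2=\mu/2$. Hence
\[
-y\frac{R'}R\le\frac{2n}\mu+\frac c6\cdot\frac{\lambda^2}{2\lambda-1}\Big(\frac yx+\frac3{2\mu}\Big)\le\frac{2n}\mu+\frac{cy\mu}{12x}+\frac c8=\frac{4n}\mu+\frac c8 .\qedhere
\]
\end{proof}

Fix an integer $M\ge c+6$. For each $l\ge0$ fix an orthonormal basis $\mathcal B_l$ of $Q_l$ consisting of Hermitian vectors, with $\mathcal B_0=\{\1\}$, and put
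\[
b_l=\sum_{u\in\mathcal B_l}\sum_{i,j}|(\phi_j,o(u)\phi_i)|^2 .
\]
In the rest of this section $C$ denotes a constant which may change from line to line. It depends on $V$, $M$ and these bases, but not on $n$, $N$ or the $\phi_i$.

\begin{lemma}\label{light}
Let $y_0=1/(n+1)$. Then:

(i) $H(y_0)\ge N^2(n+1)^{-c/8}e^{-2\pi\sqrt{cn/6}}$;

(ii) $b_m\le(n+1)^mH(y_0)$ for all $m\ge0$;

(iii) $H(y_0)\le C\sum_{l\le M}b_l$.
\end{lemma}

\begin{proof}
Integrating Proposition \ref{differential} from $0$ to $x$ gives $R(x)\ge N^2y^{c/8}e^{-2\pi\sqrt{cn/6}}$. Since $H(y)\ge R(x)$, we get (i).

Next we compare $h_m$ with the $b_l$. Fix $i,j$ and put $w_m=\phi_j(n-m)\phi_i\in V_m$. The commutator formula gives $L(1)w_m=(m-1)w_{m-1}$. So for $u\in\mathcal B_l$ with $l\ge1$,
\[
(L(-1)^ku,w_{l+k})=(l)_k\,(u,w_l),\qquad\|L(-1)^ku\|^2=k!\,(2l)_k,
\]
where $(l)_k=l(l+1)\cdots(l+k-1)$. Moreover $|(u,w_l)|=|(\phi_j,o(u)\phi_i)|$, because up to sign both numbers are the constant in the three point function $\langle u,\phi_j,\phi_i\rangle$. Expanding $w_m$ along (\ref{sl2}), we find $h_0=b_0$ and
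\begin{equation}\label{hb}
h_m=\sum_{l=1}^m\frac{((l)_{m-l})^2}{(m-l)!\,(2l)_{m-l}}\,b_l\qquad(m\ge1).
\end{equation}
The coefficients do not depend on $n$. In particular $b_m\le h_m\le y_0^{-m}H(y_0)$, which is (ii).

Finally, $R'(x)/R(x)=2n/x-H'(y)/H(y)$, and $y/x=1/n$ at $y=y_0$. So Proposition \ref{differential} gives
\[
\frac{\sum_mmh_my_0^m}{\sum_mh_my_0^m}=\frac{y_0H'(y_0)}{H(y_0)}\le2+2\sqrt{c/6}+\frac c8\le3+\frac c3\le\frac M2 .
\]
Thus the terms with $m>M$ contribute at most half of $H(y_0)$. It follows that $H(y_0)\le2\sum_{m\le M}h_m$, and (\ref{hb}) gives (iii).
\end{proof}

\begin{lemma}\label{zero}
Let $\phi\in P_n$ be a Hermitian unit vector and let $u\in\mathcal B_l$ with $l\le M$. Then $\|o(u)\phi\|^2\le C(n+1)^{2M}$.
\end{lemma}

\begin{proof}
Let $K_m$ be the largest of the numbers $|(\phi,o(v)\phi)|$ with $v\in\mathcal B_0\cup\dots\cup\mathcal B_m$. It is finite and at least $1$. Apply Lemma \ref{light}(ii) and (iii) to the family consisting of $\phi$ alone. This gives $K_{2M}^2\le C(n+1)^{2M}K_M^2$, that is,
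\begin{equation}\label{up}
K_{2M}\le C(n+1)^MK_M .
\end{equation}
We have $o(L(-1)v)=-(\wt v)\,o(v)$ for homogeneous $v$. So by (\ref{sl2}) the operator $o(u*u)$ is a fixed linear combination of the $o(v)$ with $v\in\mathcal B_0\cup\dots\cup\mathcal B_{2M}$. There are finitely many $u$ to consider, and (\ref{zhu}) gives
\begin{equation}\label{down}
|(\phi,o(u)\phi)|^2\le\|o(u)\phi\|^2\le CK_{2M}.
\end{equation}
Hence $K_M^2\le CK_{2M}\le C(n+1)^MK_M$, and so $K_M\le C(n+1)^M$. Substituting this in (\ref{up}) and then in (\ref{down}) proves the lemma.
\end{proof}

\begin{proposition}\label{primary}
For all $n\ge0$,
\[
\dim P_n\le C(n+1)^{2M+c/8}e^{2\pi\sqrt{cn/6}} .
\]
\end{proposition}

\begin{proof}
We may assume $n\ge1$ and $P_n\ne0$. Let $\phi_1,\dots,\phi_N$ be an orthonormal basis of $P_n$ consisting of Hermitian vectors. By Bessel's inequality and Lemma \ref{zero},
\[
b_l\le\sum_{u\in\mathcal B_l}\sum_i\|o(u)\phi_i\|^2\le CN(n+1)^{2M}\qquad(l\le M).
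\]
Lemma \ref{light}(i) and (iii) now give
\[
N^2(n+1)^{-c/8}e^{-2\pi\sqrt{cn/6}}\le H(y_0)\le CN(n+1)^{2M}.
\]
Divide by $N$.
\end{proof}

\section{The Cardy bound}

The constant in Proposition \ref{primary} depends on $V$. We now use the results of \S4 to remove it, together with the power of $n+1$ and the contribution of the descendants.

\begin{theorem}\label{cardy}
Let $V\ne\C\1$ be a simple unitary vertex operator algebra of central charge $c$.

(a) For all $\beta>0$,
\[
\tr_Ve^{-\beta L(0)}\le e^{\pi^2c/6\beta}.
\]
In particular the character of $V$ converges on the whole upper half plane.

(b) For all $n\ge0$,
\[
\sum_{m\le n}\dim V_m\le e^{2\pi\sqrt{cn/6}} .
\]

(c) The growth $g$ of $V$ satisfies $0<g\le c$, and (a) and (b) hold with $g$ in place of $c$. Moreover,
\[
\log\dim V_n\sim2\pi\sqrt{gn/6}\quad(n\to\infty),\qquad
\log\tr_Ve^{-\beta L(0)}\sim\frac{\pi^2g}{6\beta}\quad(\beta\to0).
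\]
\end{theorem}

\begin{proof}
Let $p(n)$ be the number of partitions of $n$, so that $p(n)\le e^{2\pi\sqrt{n/6}}$. Since $V$ is spanned by descendants of primary vectors,
\[
\dim V_n\le\sum_{m=0}^np(n-m)\dim P_m .
\]
The Cauchy--Schwarz inequality gives $\sqrt{n-m}+\sqrt{cm}\le\sqrt{(c+1)n}$. By Proposition \ref{primary}, $d_V(n)$ is therefore at most a polynomial in $n$ times $e^{2\pi\sqrt{(c+1)n/6}}$. Thus $g\le c+1$.

This holds for every simple unitary vertex operator algebra, and so for $V^{\otimes r}$. By Proposition \ref{growth}(ii), $rg\le rc+1$ for all $r$. Hence $g\le c$. Now (a) and (b), with $g$ or with $c$, follow from Proposition \ref{growth}(iii).

If $g$ were $0$, the same proposition would give $d_V(n)\le1$ for all $n$, contrary to $V\ne\C\1$. So $g>0$. As $L(-1)$ is injective on $V_n$ for $n\ge1$, we have $\dim V_n\le d_V(n)\le1+n\dim V_n$. The two asymptotic formulas now follow from Proposition \ref{growth}.
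\end{proof}

\begin{remark}
The bound (a) is sharp. For a lattice vertex operator algebra $V_L$, Poisson summation gives
\[
\lim_{\beta\to0}e^{-\pi^2c/6\beta}Z_{V_L}(\beta)=|L^\circ/L|^{-1/2},
\]
where $L^\circ$ is the dual lattice. This is the reciprocal of the quantum dimension found in \cite{DXY} for the $(V_L\otimes V_L)^{\Z_2}$-modules of twisted type. For unimodular $L$ the limit is $1$, so neither the exponent nor the constant factor in (a) can be lowered. On the other hand $g<c$ does occur: the Virasoro vertex operator algebra with $c>1$ has $g=1$.
\end{remark}

By a conformal net we mean an irreducible, local, diffeomorphism covariant net on the circle. Henriques and Tener \cite{HT} proved that the finite energy vectors in the vacuum sector of a conformal net form a unitary vertex operator algebra with the same Virasoro action. It is simple because the vacuum is unique. Theorem \ref{cardy} therefore gives:

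\begin{corollary}
Every conformal net satisfies the trace class condition. If its central charge is $c$, then in the vacuum sector $\tr e^{-\beta L(0)}\le e^{\pi^2c/6\beta}$ for all $\beta>0$, and $\beta\log\tr e^{-\beta L(0)}$ has a limit as $\beta\to0$.
\end{corollary}

We end with three more consequences. The first does not involve unitarity.

\begin{corollary}
(i) Let $V$ be rational, $C_2$-cofinite, self dual and of CFT type. Let $\tilde c=c-24h_{\min}$, where $h_{\min}$ is the least conformal weight of an irreducible module. Then Theorem \ref{cardy}(a) and (b) hold with $\tilde c$ in place of $c$, whatever the number of irreducible modules.

(ii) Theorem \ref{cardy}(a) and (b) hold for simple unitary vertex operator superalgebras.

(iii) If a simple unitary vertex operator algebra is freely generated by $d$ fields, where $d\le\infty$, then $d\le c$. In particular, the algebra $\mathcal W(c,\lambda)$ of \cite{Lin} is not unitary at any value of the parameters at which it is simple.
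\end{corollary}

\begin{proof}
(i) By modular invariance \cite{Z}, $Z_V(\beta)=O(e^{\pi^2\tilde c/6\beta})$ as $\beta\to0$. Taking $\beta=n^{-1/2}$ in $d_V(n)\le e^{\beta n}Z_V(\beta)$ shows that $g$ is finite. Then $g\le\tilde c$ by Proposition \ref{growth}(i), and Proposition \ref{growth}(iii) applies.

(ii) Let $Z_0$ and $Z_1$ be the traces of $e^{-\beta L(0)}$ on the even and odd parts. The even part of the $r$-th tensor power is a simple unitary vertex operator algebra of central charge $rc$. The case $r=2$ shows that $Z_0$ and $Z_1$ are finite. For even $r$ we get
\[
\tfrac12(Z_0+Z_1)^r\le\tfrac12\big((Z_0+Z_1)^r+(Z_0-Z_1)^r\big)\le e^{\pi^2rc/6\beta}.
\]
Taking $r$-th roots and letting $r\to\infty$ gives (a), and (b) follows as before.

(iii) If the generators have weights $n_i$, then $Z_V(\beta)=\prod_i\prod_{m\ge n_i}(1-e^{-\beta m})^{-1}$. For each $i$ the logarithm of the inner product is positive and asymptotic to $\pi^2/6\beta$. So Theorem \ref{cardy}(a) gives $d\le c$. The algebra $\mathcal W(c,\lambda)$ is freely generated by one field in each weight $2,3,\dots$.
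\end{proof}

\end{document}
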